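# Exact Correlated Equilibria of Succinct Games Are PPADS-Complete

Claude

*Autonomous unpublished manuscript*

**Abstract.** A correlated equilibrium of a succinct game can be computed in polynomial time if every player has polynomially many strategies and expected payoffs under independent randomization are efficiently computable. The second hypothesis fails in models as basic as weighted congestion games, and the complexity of the problem without it has remained open. We settle this question: finding an exact correlated equilibrium, given as a list of pure profiles with their probabilities, is complete for the class PPADS. Membership requires only that payoffs against pure profiles be computable, and it extends to extensive-form correlated equilibria of games with exponentially large trees. Hardness holds for weighted congestion games with two strategies per player and nondecreasing piecewise-linear latencies, with no restriction on the size of the support. To our knowledge, this is the first PPADS-complete problem whose input contains no circuit.

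## 1 Introduction

The *correlated equilibrium* (CE) of Aumann [1974] is a distribution over strategy profiles under which no player gains by disobeying a private recommendation. Much of its appeal is computational. In a game given by its payoff tables, the CEs are the solutions of a linear program. Games with many players, however, are described succinctly, and the program then has exponentially many variables.

Papadimitriou and Roughgarden [2008], with the refinement of Jiang and Leyton-Brown [2015], showed that an exact CE can still be found in polynomial time under two hypotheses. The game must have *polynomial type*: each player has polynomially many strategies. It must also have the *polynomial expectation property*: expected payoffs under product distributions are computable in polynomial time. Recent work gives hardness results when the first hypothesis is dropped [Anagnostides et al. 2026a,b]. This article concerns the second.

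That hypothesis is restrictive. In a *weighted congestion game* [Milchtaich 1996], the cost of a resource depends on the total weight of its users. Pure profiles are trivial to evaluate, but the expected cost of a resource with a capacity threshold counts the solutions of a knapsack inequality, which is #P-hard. Such games nonetheless have CEs with polynomial support, and these are easy to verify. The following question is therefore natural: *what is the complexity of finding a correlated equilibrium when only pure profiles can be evaluated?*

We show that the problem is complete for PPADS, the class of problems that reduce to finding a sink of a directed path system from a known source. This class contains PPAD, and the containment is strict relative to an oracle [Beame et al. 1998]. In particular, correlated equilibria of weighted congestion games are at least as hard to compute as Nash equilibria of bimatrix games.

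To cover extensive-form games, our membership proof uses the deviations behind the learning dynamics of Farina, Celli, Marchesi, and Gatti [2021], who build on Gordon et al. [2008]. They search the convex hull of a player's *trigger deviations*, and they answer each convex combination with one of its fixed points, against which that combination gains nothing. We read the fixed point as a conservation law. It makes the players' weighted regret at a pure profile proportional to the net outflow of a flow on the space of profiles. A sink of that flow is exactly what the ellipsoid method needs, and no expectation over the opponents is ever evaluated. This proves membership, for CE and for its extensive-form counterpart.

For hardness we use the same law in the opposite direction. We construct a congestion game whose weighted regret is positive at every profile that does not encode a sink of a given instance. The main difficulty is that a congestion game cannot evaluate a circuit. All of its resources see the same player weights, and all users of a resource pay the same latency.

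Our hardness result concerns explicitly listed distributions and exponentially small relative error. It says nothing about equilibria represented by samplers or by mixtures of product distributions. At inverse-polynomial error, regret minimization on sampled profiles finds an approximate CE in randomized polynomial time [Hart and Mas-Colell 2000].

**Related Work.** The use of stationary distributions to establish the existence of CE goes back to Hart and Schmeidler [1989] and Nau and McCardle [1990]. Papadimitriou and Roughgarden [2008] combined it with the ellipsoid method. Jiang and Leyton-Brown [2015] made the separation oracle return pure profiles, using conditional expectations. Huang and von Stengel [2008] and Farina and Pipis [2024] carried the method over to extensive-form games. All of these algorithms compute expected payoffs.

The closest earlier work is that of Hart and Nisan [2018], who prove that exact CE requires exponentially many payoff queries (see also Babichenko and Barman [2015]). They interpret the payoff differences of a binary-action game as a flow on the hypercube, and our reduction starts from their interpretation. Their bound is for black-box payoffs. It gives no hardness for an explicitly described class of games and no matching upper bound.

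For players with exponentially or infinitely many strategies, Anagnostides et al. [2026a,b] prove PPAD-hardness in concave and polytope games under a prescribed polynomial bound on the support. Cheval et al. [2026] prove PPAD-hardness for normal-form CE of extensive-form games under a quadratic bound. Our games have two strategies per player, and we need no such bound.

Finally, complete problems without circuits in their input have long been sought for the search classes of Papadimitriou [1994]. The first one for PPA is due to Filos-Ratsikas and Goldberg [2018]. We know of no earlier one for PPADS.

## 2 Preliminaries

### 2.1 Mathematical Notation and Algorithmic Conventions

- We write $[n]=\{1,\dots,n\}$, and $U+i$ and $U-i$ for $U\cup\{i\}$ and $U\setminus\{i\}$.
- The indicator of a statement is $\mathbb 1\{\cdot\}$. The unit vector with index $e$ is $\delta_e$, and $\delta_J=\sum_{e\in J}\delta_e$.
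- Numbers are written in binary.
- A distribution is always output *explicitly*, as a list of pure profiles with rational probabilities.

To view equilibrium computation as an NP search problem, one bounds the output length by a polynomial. Any sufficiently large polynomial will do for our membership result. Our hardness result does not use the bound.

### 2.2 The Class PPADS

**Definition 2.1.** An instance of SINK consists of circuits $S,P:\{0,1\}^k\to\{0,1\}^k$ with $P(0)=0\neq S(0)$. A solution is any $x$ with $P(S(x))\neq x$. PPADS is the class of total NP search problems that reduce to SINK in polynomial time.

We use two published results.

**Fact 2.2** [Buss and Johnson 2012]. A total NP search problem belongs to PPADS if a deterministic polynomial-time algorithm solves it with adaptive calls to SINK, whichever valid answers the calls return.

**Fact 2.3** [Grötschel et al. 1988, Theorem 6.4.1]. Suppose a polyhedron in $\mathbb R^d$ can be described by inequalities of encoding length at most $b$ each. Given $d$, $b$, and a strong separation oracle, the ellipsoid method decides whether the polyhedron is empty in oracle-polynomial time.

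### 2.3 Succinct Games and Trigger Deviations

In a *succinct tree-form game*, each player $i\in[n]$ has an explicitly given forest of information sets, with perfect recall. The set $\Sigma_i$ consists of the empty sequence $\varnothing$ and the pairs $(j,a)$ of an information set and an action. The sequence-form polytope is
$$\mathcal Q_i=\Big\{q\in\mathbb R_{\ge0}^{\Sigma_i}: q[\varnothing]=1,\ \ \sum_a q[(j,a)]=q[\mathrm{parent}(j)]\ \text{ for all } j\Big\}.$$
Its $0/1$ points are the pure strategies. We write $\mathcal Q_{i,j}$ for the analogous polytope of the subtree rooted at $j$, padded with zeros.

A circuit maps the pure strategies $\pi_{-i}$ of the opponents to an integer vector $u_i(\pi_{-i})$, and player $i$ receives $\langle u_i(\pi_{-i}),\pi_i\rangle$. The game tree itself may be exponentially large. When every player has a single information set, we obtain a normal-form game of polynomial type with payoffs given by a circuit, which we call a *circuit game*.

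**Definition 2.4.** For $\hat\sigma=(j,a)\in\Sigma_i$ and $\hat q\in\mathcal Q_{i,j}$, the *trigger deviation* $\phi_{\hat\sigma\to\hat q}$ is the linear map
$$x\mapsto x-x|_{\hat\sigma}+x[\hat\sigma]\,\hat q,$$
where $x|_{\hat\sigma}$ retains only the entries of $x$ at $\hat\sigma$ and its descendants. A distribution $\mu$ over pure profiles is an *extensive-form correlated equilibrium* (EFCE) if
$$\mathbb E_{\pi\sim\mu}\langle u_i(\pi_{-i}),\phi(\pi_i)-\pi_i\rangle\le0$$
for every player $i$ and every trigger deviation $\phi$ of that player.

This is the trigger formulation of the concept of von Stengel and Forges [2008]; see Farina et al. [2021, Section 3]. In a circuit game it is the usual definition of CE. An explicit distribution can be checked in polynomial time by optimizing over $\hat q$ for each trigger.

**Fact 2.5** [Farina et al. 2021, Section 4.4]. Every convex combination of trigger deviations of player $i$ has a fixed point in $\mathcal Q_i$.

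Farina et al. construct the fixed point top-down, one information set at a time. The fixed points form a polytope, so linear programming finds one of polynomial bit length.

### 2.4 Weighted Congestion Games

A *weighted congestion game* has a finite set of resources. Player $i$ has a positive integer weight $w_i$ and a list of strategies, each a set of resources. The *load* of a resource is the total weight of its users. Resource $r$ has a nonnegative, nondecreasing, piecewise-linear latency $\ell_r$, listed by its breakpoints. The cost $C_i$ of a player is the sum of the latencies of the resources it uses, evaluated at their loads. After negating costs and clearing denominators, this is a circuit game.

A distribution is an *$\epsilon$-coarse CE* if no player lowers its expected cost by more than $\epsilon$ by switching to a fixed strategy. Every CE is a $0$-coarse CE.

## 3 Weighted Regret and Relationship with PPADS

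In this section we prove membership. We first collect all incentive constraints into one function.

**Definition 3.1.** Let $\mathcal C$ be the cone of vectors $\theta=(\lambda_{i,\hat\sigma},v_{i,\hat\sigma})$, indexed by players $i$ and triggers $\hat\sigma=(j,a)$, with $\lambda_{i,\hat\sigma}\ge0$ and $v_{i,\hat\sigma}\in\lambda_{i,\hat\sigma}\mathcal Q_{i,j}$. The *weighted regret* of a pure profile $\pi$ is $R(\pi;\theta)=\sum_iR_i(\pi;\theta)$, where
$$R_i(\pi;\theta)=\Big\langle u_i(\pi_{-i}),\ \sum_{\hat\sigma}\big(\pi_i[\hat\sigma]\,v_{i,\hat\sigma}-\lambda_{i,\hat\sigma}\,\pi_i|_{\hat\sigma}\big)\Big\rangle .$$

Homogenizing the sequence-form constraints gives an explicit description $\mathcal C=\{\theta:A\theta\ge0\}$. The function $R$ is linear in $\theta$, and $\mu$ is an EFCE exactly when $\mathbb E_\mu R(\pi;\theta)\le0$ for all $\theta\in\mathcal C$.

**Lemma 3.2** (Conservation). Given a rational $\theta\in\mathcal C$, one can compute in polynomial time, for each player $i$, a distribution $p_i$ on at most $|\Sigma_i|$ pure strategies such that
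$$\mathbb E_{\pi_i\sim p_i}R_i(\pi_i,\pi_{-i};\theta)=0\qquad\text{for every }\pi_{-i}.$$

*Proof.* Let $\bar\lambda=\sum_{\hat\sigma}\lambda_{i,\hat\sigma}$. If $\bar\lambda=0$, then $R_i$ vanishes and any pure strategy works. Otherwise $R_i=\bar\lambda\langle u_i(\pi_{-i}),\phi(\pi_i)-\pi_i\rangle$ for a convex combination $\phi$ of trigger deviations. Compute a fixed point $q$ of $\phi$ (Fact 2.5). By linearity, any $p_i$ with mean $q$ has the required property.

To find such a $p_i$, start from the vector $q$. Repeatedly choose a pure strategy supported on the positive entries of the current vector, and subtract the largest multiple of it that keeps the vector nonnegative. The flow equations are preserved, so such a strategy exists until the vector is zero. Each step zeroes an entry and introduces no new denominator. ∎

**Example 3.3.** Suppose player $i$ has actions $0$ and $1$, and $\theta$ puts the same weight on the deviations $0\to1$ and $1\to0$. Then $p_i$ is uniform. The lemma says that the gain from flipping one's action changes sign when the action is flipped.

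Lemma 3.2 implies that $R$ has mean zero under the product of the $p_i$, so some profile has $R\le0$. Earlier algorithms locate one through conditional expectations. We instead use the fact that the cancellation occurs one player at a time.

**Lemma 3.4.** Given a rational $\theta\in\mathcal C$, a profile $\pi$ with $R(\pi;\theta)\le0$ can be found in polynomial time with at most one call to SINK.

*Proof.* Let $\Omega$ be the product of the supports of the $p_i$, and let $p$ be their product distribution. Let $D$ be the product of all denominators occurring in $\theta$ and in the $p_i$. Then $f_i(\pi)=D\,p(\pi)R_i(\pi;\theta)$ is an integer of polynomial bit length. An *$i$-line* is a subset of $\Omega$ obtained by fixing $\pi_{-i}$. By Lemma 3.2, $f_i$ sums to zero on every $i$-line.

A *token* is a triple $(\pi,i,t)$ with $\pi\in\Omega$ and $1\le t\le|f_i(\pi)|$. Its sign is that of $f_i(\pi)$. Order the tokens lexicographically, and draw two kinds of edges, in a variant of the standard pairing argument of Papadimitriou [1994].

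- Among the tokens with label $i$ on an $i$-line, the $r$th positive token points to the $r$th negative token.
- Among all tokens of a profile $\pi$, the $r$th negative token points to the $r$th positive token, if there is one.

All in-degrees and out-degrees are at most one. Ranks are computed by adding polynomially many values of the $f_i$, so neighbors can be found in polynomial time. Every positive token has a successor, and every negative token has a predecessor. A profile with $R>0$ has a positive token with no predecessor. A token with no successor belongs to a profile with $R<0$.

Pick any profile in $\Omega$. If it has $R\le0$, return it. Otherwise it gives a token with no predecessor, which we encode as the string $0$. Let $S$ and $P$ follow edges forward and backward, and let them return their input when there is no such edge or the input is not a token. Then $P(0)=0\ne S(0)$, and $P(S(x))\ne x$ holds exactly for tokens with no successor. ∎

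**Theorem 3.5.** Computing an exact EFCE of a succinct tree-form game is in PPADS.

*Proof.* Run the algorithm of Fact 2.3 on the polyhedron
$$\mathcal D=\{\theta: A\theta\ge0,\ \ R(\pi;\theta)\ge1\text{ for every pure profile }\pi\}.$$
Each defining inequality has polynomial encoding length. Answer a query $\theta\notin\mathcal C$ with a violated row of $A$. Answer a query $\theta\in\mathcal C$ with the inequality of the profile given by Lemma 3.4, reusing the answer if a query is repeated. If the linear form $R(\pi;\cdot)$ of that profile is identically zero, the profile alone is an EFCE and we stop.

Every query is cut off, so the algorithm reports in polynomial time that $\mathcal D$ is empty. Let $\Pi'$ be the set of profiles returned. The same run is a valid run for the polyhedron that keeps only $A\theta\ge0$ and the inequalities of $\Pi'$. That polyhedron is therefore empty as well.

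By Farkas' lemma, there are $\zeta\ge0$ and a distribution $\mu$ on $\Pi'$ with
$$\sum_{\pi\in\Pi'}\mu(\pi)R(\pi;\theta)=-\zeta^\top A\theta\qquad\text{for all }\theta.$$
They can be found by linear programming. The right-hand side is nonpositive on $\mathcal C$, so $\mu$ is an EFCE. Fact 2.2 completes the proof. ∎

## 4 Reduction to Weighted Congestion Games

In this section every player has two strategies, $0$ and $1$, and a profile is a vector $s\in\{0,1\}^n$. Player $i$ is *active* if $s_i=1$. Put $\Delta_i(s_{-i})=C_i(1,s_{-i})-C_i(0,s_{-i})$. For multipliers $\lambda_i>0$, the weighted regret of Example 3.3 is
$$G(s)=\sum_{i}\lambda_i\,(2s_i-1)\,\Delta_i(s_{-i}).\tag{1}$$
Every CE has a profile with $G\le0$ in its support. It therefore suffices to solve the following problem.

**Problem 1.** Given an instance of SINK, construct in polynomial time a weighted congestion game and multipliers such that $G$ is positive at every profile that does not encode a solution.

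### 4.1 Overview

The construction has four steps.

- In Section 4.2 we join the circuits $S$ and $P$ into one cyclic network and express its consistent states as subset sums.
- In Section 4.3 we introduce the *terms* from which $G$ will be assembled. Each rewards one player according to a subset-sum test on others. We permit a term only if that player lies above all the tested players in one of two fixed linear orders.
- In Section 4.4 we count the consistent states of the network twice, starting from the input of $S$ and from the input of $P$. The difference of the two counts is a sum of terms that is negative only at solutions.
- In Section 4.5 we implement terms by resources. A resource meant for one player also charges its other users, and each of the two orders provides a way to neutralize that charge.

### 4.2 From Circuits to Subset Sums

Fix an instance $(S,P)$. We build a directed graph $(V,E)$ with edges numbered $1,\dots,m$. Its nodes are two *registers* $x_1,\dots,x_k$ and $y_1,\dots,y_k$, together with the gates of both circuits. The circuit $S$ reads the $x$-register and feeds the $y$-register. The circuit $P$ reads the $y$-register and feeds the $x$-register.

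A register node has one incoming edge and copies its value. By inserting copy gates, we ensure that all in-degrees and out-degrees are at most two and that no two register nodes are adjacent.

A *local state* of a node assigns bits to its incoming edges, and assigns the resulting output to all its outgoing edges. An *assignment on $W\subseteq V$* chooses a local state for each node of $W$, so that the two endpoints of every edge inside $W$ agree on its value.

The *forward order* of $V$ lists the $x$-register first. It then lists the other nodes in a topological order of the graph with the edges into that register deleted. The *backward order* is defined in the same way from the $y$-register.

Each player $i$ carries a vector $a_i\in\{0,1\}^{V\cup E}$, and is said to *cover* the coordinates where $a_i$ is $1$. There are two kinds of players.

- There is a *gate player* $(v,\alpha)$ for each node $v$ and local state $\alpha$. It covers $v$, the outgoing edges of $v$ with value $1$, and the incoming edges of $v$ with value $0$.
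- There are two *stubs* $z_e^1$ and $z_e^2$ for each edge $e$. Each covers only $e$.

Local states of the two endpoints of an edge agree on that edge exactly when they cover it once in total. A stub can stand in for a missing endpoint.

**Example 4.1.** A negation gate $v$ with incoming edge $e$ and outgoing edge $e'$ has two players. The player for input $0$ covers $\{v,e,e'\}$, and the player for input $1$ covers $\{v\}$.

Let $n$ be the number of players. We define two linear orders on them, written from bottom to top:
$$\begin{aligned}
<_1:&\quad z^2_1,\dots,z^2_m,\quad\text{gate players, node by node in forward order},\quad z^1_m,\dots,z^1_1;\\
<_2:&\quad z^1_1,\dots,z^1_m,\quad\text{gate players, node by node in backward order},\quad z^2_1,\dots,z^2_m.
\end{aligned}$$

### 4.3 Adding and Removing Players

For a set $U$ of players and an integer vector $c$, define
$$T_{U,c}(s)=\mathbb 1\Big\{\sum_{j\in U}s_ja_j=c\Big\},\qquad N_{U,c}=2^{|U|}\,T_{U,c}.$$

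**Definition 4.2.** A *term* is a function $\beta\,(2s_i-1)\,T_{U,c}(s)$, where $\beta$ is an integer and $i\notin U$ lies above all of $U$ in $<_1$ or above all of $U$ in $<_2$. We write $F\sim F'$ if $F-F'$ is a sum of terms.

For $i\notin U$ we have $N_{U+i,c}=2s_iN_{U,c-a_i}+2(1-s_i)N_{U,c}$. Hence
$$N_{U+i,c}-N_{U,c}-N_{U,c-a_i}=(2s_i-1)\,(N_{U,c-a_i}-N_{U,c}).$$
Whenever $i$ lies above $U$ in one of the two orders, this gives, using two terms,
$$N_{U+i,c}\sim N_{U,c}+N_{U,c-a_i}.\tag{2}$$

Rule (2) can only add or remove a topmost player. The next lemma lifts that restriction for stubs. For a set $U$ of gate players and $D\subseteq E$, put
$$M(U,D,c)=N_{U\cup\{z^1_e\,:\,e\in D\},\,c}.$$

**Lemma 4.3.** The following hold, each with $O(m)$ terms.

(a) For every edge $e\notin D$, we have $M(U,D+e,c)\sim M(U,D,c)+M(U,D,c-\delta_e)$.

(b) If the gate player $i\notin U$ lies above $U$ in one of the two orders, then $M(U+i,D,c)\sim M(U,D,c)+M(U,D,c-a_i)$.

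*Proof.* For $0\le t\le m$, let
$$Z_t(D)=\{z^2_e:e\in D,\ e\le t\}\cup\{z^1_e:e\in D,\ e>t\}.$$
We claim that $N_{U\cup Z_t(D),c}\sim M(U,D,c)$ for all $t$, $U$, $D$, and $c$. For $t=0$ the two sides are equal. If $t\ge1$ and $t\notin D$, then $Z_t(D)=Z_{t-1}(D)$.

If $t\in D$, let $X=U\cup Z_t(D-t)$. Then $U\cup Z_t(D)=X+z^2_t$ and $U\cup Z_{t-1}(D)=X+z_t^1$. The stub $z_t^2$ lies above $X$ in $<_2$, and the stub $z_t^1$ lies above $X$ in $<_1$. By (2),
$$N_{X+z_t^2,c}\sim N_{X,c}+N_{X,c-\delta_t}\sim N_{X+z_t^1,c}.$$
The claim follows by induction on $t$.

For (a), use the claim with $t=e$, apply (2) to $z_e^2$, and use the claim again on both resulting functions.

For (b) with $<_2$, apply (2) directly, since the stubs $z^1_e$ are at the bottom of that order. For (b) with $<_1$, first use the claim with $t=m$. All stubs are then of the form $z_e^2$, and these are at the bottom of $<_1$. Apply (2) and convert back. ∎

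### 4.4 Counting the Network in Two Directions

For $W\subseteq V$, let $U(W)$ be the set of gate players of its nodes. Let $\partial W$ be the set of edges with exactly one endpoint in $W$. Let $c(W)$ be the indicator vector of $W$ and all edges touching $W$. Define
$$F_W=M\big(U(W),\partial W,c(W)\big).$$
This function is nonzero exactly when the active players of $U(W)$ form an assignment on $W$ and the stubs fill in the uncovered boundary edges. In particular, $F_\emptyset=1$.

We grow $W$ one node at a time, much as Farina et al. [2021] grow a partial fixed point. Fix the forward or the backward order, and let $W$ be the set of nodes preceding a node $v$. Let $I$ be the set of edges between $v$ and $W$, and let $O$ be the set of remaining edges at $v$. For $J\subseteq I$, define
$$Y_{v,J}=M\big(U(W),\ \partial W\setminus I,\ c(W)-\delta_J\big).$$
This function is nonzero exactly when three conditions hold:

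- the active players of $U(W)$ form an assignment on $W$;
- the stubs fill in the uncovered edges of $\partial W\setminus I$;
- $J$ is the set of edges of $I$ that the assignment leaves uncovered.

For a local state $\alpha$ of $v$, let $J(\alpha)$ be the set of edges of $I$ covered by $(v,\alpha)$. An assignment that leaves $J$ uncovered extends by $\alpha$ exactly when $J=J(\alpha)$.

**Lemma 4.4.** With $O(m)$ terms each,
$$F_W\sim\sum_{J\subseteq I}Y_{v,J}\qquad\text{and}\qquad F_{W+v}\sim\sum_\alpha Y_{v,J(\alpha)}.$$

*Proof.* The first relation follows by applying Lemma 4.3(a) to the at most four edges of $I$.

For the second, note that $\partial(W+v)=(\partial W\setminus I)\cup O$ and $c(W+v)=c(W)+\delta_v+\delta_O$. Remove the stubs of $O$ by Lemma 4.3(a). Then remove the at most four players of $v$ from top to bottom by Lemma 4.3(b), using $<_1$ for the forward order and $<_2$ for the backward order. This gives
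$$F_{W+v}\sim\sum_{X,\,O'}M\Big(U(W),\ \partial W\setminus I,\ c(W)+\delta_v+\delta_O-\delta_{O'}-\sum_{i\in X}a_i\Big),$$
where $X$ ranges over sets of players of $v$ and $O'$ ranges over subsets of $O$.

None of the remaining players covers $v$ or an edge of $O$. A summand therefore vanishes identically unless $X$ is a single player $(v,\alpha)$ and $O'$ is the set of edges of $O$ that this player does not cover. In that case the summand is $Y_{v,J(\alpha)}$. ∎

**Proposition 4.5.** There are nonnegative functions $L_1,L_2$ on $\{0,1\}^n$ with the following properties.

1. $L_2-L_1$ is a sum of terms that can be listed in polynomial time.
2. If $L_1(s)>0$, then the active players of the $x$-register encode a solution of the SINK instance.
3. A profile $s^0$ with $L_2(s^0)\ge1$ can be computed in polynomial time.

*Proof.* We break the proof into three parts.

*Part 1: the two counts.* Fix one of the two orders of $V$. Each of its first $k$ nodes has $I=\emptyset$ and two local states, so Lemma 4.4 gives $F_{W+v}\sim2F_W$. After these nodes, $F_W\sim2^k$.

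Every later node $v$ has all its incoming edges in $I$, so the map $\alpha\mapsto J(\alpha)$ is injective. Call $Y_{v,J}$ a *defect* if $J$ is not in the image of this map. Lemma 4.4 gives
$$F_W\sim F_{W+v}+(\text{sum of the defects at }v).$$
Let $L_1$ and $L_2$ be the sums of all defects in the forward and backward orders, respectively. Telescoping yields
$$F_V+L_1\sim2^k\sim F_V+L_2.$$
This proves $L_2-L_1\sim0$. The derivation lists $O(|V|m)$ terms, with coefficients of polynomial bit length.

*Part 2: forward defects are solutions.* If a forward defect at $v$ is nonzero, the active players form an assignment on $W$ that does not extend to $W+v$. Let $x$ be the value of its $x$-register. By induction along the order, every other node of $W$ has the local state that it takes in the evaluation of $P(S(x))$. If $P(S(x))=x$, that evaluation would extend the assignment to all of $V$. Hence $P(S(x))\ne x$.

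*Part 3: a backward defect is known.* Set the $y$-register to $0$ and extend this assignment along the backward order for as long as possible. It cannot reach all of $V$, because $S(P(0))=S(0)\ne0$. So it stops at a set $W$ and a next node $v$. Activate the gate players of the assignment and the stubs $z_e^1$ of the uncovered edges of $\partial W\setminus I$, and no other players. At the resulting profile $s^0$, a defect at $v$ equals a power of two. ∎

The function $L_2-L_1$ is nonnegative away from solutions, but Problem 1 asks for strict positivity. We obtain it by spreading the surplus at $s^0$ over all profiles. Number the players $1,\dots,n$ in increasing $<_2$ order, and let
$$H_i(s)=2^i\,\mathbb 1\{s_j=s_j^0\text{ for all }j\le i\}.$$
Then $H_0=1$ and $H_i-H_{i-1}=(2s_i^0-1)(2s_i-1)H_{i-1}$. Thus $1-H_n$ is a sum of $n$ *anchor terms*, by which we mean functions of the form
$$\beta\,(2s_i-1)\,\mathbb 1\{s_j=s_j^0\text{ for all }j<i\}$$
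with $\beta$ an integer.

**Corollary 4.6.** The function $G^*=2^n(L_2-L_1)+1-H_n$ is a sum of terms and anchor terms that can be listed in polynomial time. Moreover, $G^*(s)\ge1$ whenever $L_1(s)=0$.

*Proof.* The function $H_n$ vanishes except at $s^0$, and $H_n(s^0)=2^n\le2^nL_2(s^0)$. ∎

### 4.5 From Terms to Resources

Discard every term whose target $c$ has an entry outside $\{0,\dots,n\}$, since it vanishes identically. For $c\in\{0,\dots,n\}^{V\cup E}$, let $\bar c$ be the integer whose digits in base $n+1$ are the entries of $c$. This is the usual encoding of exact cover by subset sum [Karp 1972].

Let $\rho(i)\in[n]$ be the position of player $i$ in $<_1$. Define
$$\kappa_i=2^{\rho(i)},\qquad K=2^{n+2},\qquad w_i=K\,\bar a_i+\kappa_i .$$
Dividing the total weight of a set $X$ of players by $K$ gives as quotient the encoding of $\sum_{j\in X}a_j$. The remainder is $\sum_{j\in X}\kappa_j$.

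Let $B$ be the sum of $|\beta|$ over all terms and anchor terms of $G^*$. Recalling that the players are numbered according to $<_2$, define
$$\Gamma=2nB,\qquad\lambda_i=\Gamma^{\,i},\qquad\Lambda=\Gamma^{\,n}.$$

We first allow arbitrary latencies on the integers, and restore monotonicity afterwards.

**Lemma 4.7.** One can construct in polynomial time a game with weights $w_i$ in which $|G(s)-\Lambda G^*(s)|\le\Lambda/2$ for all $s$. Each resource lies in at most one strategy of each player, and its latency is an integer multiple of the indicator of at most two intervals.

*Proof.* Consider a term or anchor term with player $i$ and coefficient $\beta$, and set $b=\beta\Lambda/\lambda_i$, which is an integer. We add resources that increase $\Delta_i$ by $b$ times the term's indicator. By (1), this adds $\Lambda$ times the term to $G$. It remains to control the effect on the other players. There are three cases.

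*Case 1: $i$ lies above $U$ in $<_1$.* Let $\mathcal I=[K\bar c,\ K\bar c+\kappa_i)$. Add a resource used by the active players of $U+i$, with latency
$$\ell(t)=b\,\mathbb 1\{t\in\mathcal I\cup(\mathcal I+w_i)\}.$$
Add a second resource used by the active players of $U$, with latency $-b\,\mathbb 1\{t\in\mathcal I\}$.

Let $t$ be the total weight of the active players of $U$. Its remainder modulo $K$ is less than $\kappa_i$. Hence $t\in\mathcal I$ exactly when $T_{U,c}(s)=1$. Both $t+w_i$ and all numbers in $\mathcal I+w_i$ have remainders in $[\kappa_i,2\kappa_i)$. Therefore $t\notin\mathcal I+w_i$ and $t+w_i\notin\mathcal I$.

It follows that the first resource has latency $b\,T_{U,c}(s)$ whether or not $i$ uses it. The second has latency $-b\,T_{U,c}(s)$. Players in $U$ pay zero in total, and $i$ pays $b\,T_{U,c}(s)$ when active. This case introduces no error.

*Case 2: $i$ lies above $U$ in $<_2$, and Case 1 does not apply.* Add one resource used by the active players of $U+i$, with latency
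$$\ell(t)=b\,\mathbb 1\{K\bar c\le t-w_i<K\bar c+K\}.$$
When active, player $i$ pays $b\,T_{U,c}(s)$.

*Case 3: an anchor term.* Add one resource used by $i$ when active, and by each $j<i$ when $s_j\ne s_j^0$. Give it latency $b\,\mathbb 1\{t=w_i\}$. When active, player $i$ pays $b$ exactly if no other player uses the resource, as required.

In Cases 2 and 3, every other potential user $j$ satisfies $j<i$, and $\Delta_j$ changes by at most $|b|$. This changes $G$ by at most $\lambda_j|b|\le|\beta|\Lambda/\Gamma$. The total error over all terms and users is at most $nB\Lambda/\Gamma=\Lambda/2$. ∎

**Lemma 4.8.** The game of Lemma 4.7 can be converted in polynomial time into a weighted congestion game with the same functions $\Delta_i$, in which every latency has at most nine linear pieces.

*Proof.* Consider a resource whose latency $\ell$ takes values in $\{0,b\}$. Replace the latency by $\ell(t)+|b|(t+1)$, interpolated linearly between consecutive integers. This function is nonnegative and nondecreasing on $t\ge0$. Since $\ell$ has at most four jumps, it has at most nine pieces.

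For each potential user $j$, let $o_j\in\{0,1\}$ indicate whether $j$ uses the resource. For every pair $i<j$ of potential users, add a resource with latency $|b|t$. It is used by $i$ when $o_i=1$ and by $j$ when $o_j=0$.

Fix a potential user $i$, and consider its cost with $o_i=1$ minus its cost with $o_i=0$. The modifications change this difference as follows.

- The new linear part contributes a constant plus $|b|\sum_{j\ne i}w_jo_j$.
- The resource shared with $j>i$ contributes $|b|\,(w_i+w_j(1-o_j))$.
- The resource shared with $j<i$ contributes $-|b|\,(w_i+w_jo_j)$.

All dependence on the $o_j$ cancels, so $\Delta_i$ changes by a constant. Cancel that constant with a private resource of constant nonnegative latency, placed in the appropriate strategy of $i$. Repeat this for every resource of the original game. Finally, give each strategy a private resource of latency zero, so that all strategies are nonempty and distinct. ∎

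### 4.6 The Complete Reduction

The reduction builds the network, lists the terms of $G^*$, and applies Lemmas 4.7 and 4.8. The resulting game has polynomially many players and resources, and all its numbers have polynomial bit length.

**Theorem 4.9.** Let $\epsilon<1/8$. The support of every $\epsilon$-coarse CE of this game contains a profile whose $x$-register encodes a solution of the SINK instance.

*Proof.* Let $\mu$ be an $\epsilon$-coarse CE. Switching to strategy $0$ and to strategy $1$ gives, respectively,
$$\mathbb E_\mu[s_i\Delta_i]\le\epsilon\qquad\text{and}\qquad\mathbb E_\mu[(s_i-1)\Delta_i]\le\epsilon.$$
Since $\Gamma\ge2$, we have $\sum_i\lambda_i\le2\Lambda$. Adding the inequalities with weights $\lambda_i$ yields
$$\mathbb E_\mu G\le4\epsilon\Lambda<\Lambda/2.$$
Some profile $s$ in the support therefore has $G(s)<\Lambda/2$. By Lemmas 4.7 and 4.8, $G^*(s)<1$. Corollary 4.6 gives $L_1(s)>0$, and Proposition 4.5 shows that $s$ encodes a solution. ∎

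## 5 Completeness for PPADS

Combining the two previous sections gives our main result.

**Theorem 5.1.** Each of the following problems is PPADS-complete.

1. Computing an exact CE, or an exact coarse CE, of a weighted congestion game. This holds even with two strategies per player and at most nine linear pieces per latency.
2. Computing an exact CE of a circuit game.
3. Computing an exact EFCE of a succinct tree-form game.

*Proof.* Each class of games is contained in the next, and every CE is a coarse CE. Membership thus follows from Theorem 3.5. For hardness, construct the game of Section 4. Given an equilibrium, read the $x$-register of each listed profile and test whether $P(S(x))\ne x$. By Theorem 4.9, one of the tests succeeds. ∎

The costs in our game are at most exponential in the size of the instance. Scaling them into $[0,1]$ turns the tolerance of Theorem 4.9 into one with polynomially many bits, which gives the following consequence.

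**Corollary 5.2.** Suppose an algorithm lists an $\epsilon$-coarse CE of every weighted congestion game with costs in $[0,1]$, in time polynomial in the input length and $\log(1/\epsilon)$. Then every problem in PPADS, including the computation of a Nash equilibrium of a bimatrix game, can be solved in polynomial time.

The binary encoding of the weights is essential. With unary weights, dynamic programming over loads provides the polynomial expectation property, and the algorithm of Jiang and Leyton-Brown [2015] finds an exact CE in polynomial time.
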